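\documentclass[12pt]{amsart}
\usepackage{amssymb}
\allowdisplaybreaks

\title[Spectral gap after stabilization]{Spectral gap for dense subgroups of compact Lie groups after stabilization}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem*{mainthm}{Main Theorem}
\newtheorem{corA}{Corollary}
\renewcommand{\thecorA}{\Alph{corA}}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}

\newcommand{\IF}{\mathbb F}
\newcommand{\IN}{\mathbb N}
\newcommand{\IZ}{\mathbb Z}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\newcommand{\cS}{\mathcal S}
\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}
\newcommand{\fk}{\mathfrak k}
\newcommand{\bw}{\mathbf w}
\newcommand{\bz}{\mathbf z}
\newcommand{\Ga}{\Gamma}
\newcommand{\ve}{\varepsilon}
\newcommand{\rE}{\mathrm E}
\newcommand{\cst}{\mathrm C^*}
\newcommand{\ip}[1]{\langle #1\rangle}
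\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\PU}{PU}
\DeclareMathOperator{\U}{U}
\DeclareMathOperator{\Adj}{Adj}
\DeclareMathOperator{\Op}{Op}

\begin{document}
\begin{abstract}
Every dense subgroup of a compact simple Lie group is conjectured to have spectral gap.
Bourgain--Gamburd and Benoist--de Saxc\'e proved this for subgroups with algebraic entries.
We prove a stable form of the conjecture with no arithmetic hypothesis.
If an arbitrary dense subgroup of $\mathrm{SU}(k)$ is placed on all signed $k$-tuples of coordinates,
then the resulting subgroup of $\mathrm{SU}(N)$ has spectral gap, once $N$ is large in terms of $k$ alone.
As a consequence, every universal gate set made of CNOT and one-qubit gates is efficiently universal
on a large enough register. For these gate sets, this answers a question of Harrow, Recht, and Chuang.
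\end{abstract}
\maketitle

\section{Introduction}
This paper carries the sum of squares method of \cite{kkn,ozawa} over from
property (T) to the spectral gap problem for compact Lie groups.
Let $K$ be a compact connected simple Lie group.
A subgroup $\Lambda\le K$ has \emph{spectral gap} if there are
a finite subset $S\subset\Lambda$ and $\ve>0$ such that
\[
\sum_{g\in S}(1-g)^*(1-g)\geq\ve
\]
in every nontrivial irreducible representation of $K$, or equivalently on $L^2_0(K)$.
The \emph{spectral gap conjecture} predicts that every dense subgroup has spectral gap
(see \cite{gjs,bds}).
For subgroups with algebraic entries it is proved by Bourgain--Gamburd (\cite{bg1,bg2})
and Benoist--de Saxc\'e (\cite{bds}).
For a general dense subgroup, the known lower bounds decay polylogarithmically
in the highest weight (\cite{dolgopyat,varju}).
For random generators there are zero-one laws (\cite{fisher,ps}), which do not say which
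alternative holds. See \cite{arw} for a recent account of the state of the problem.

We are interested in subgroups whose generators involve few coordinates.
A \emph{placement} is an $N\times k$ matrix $\alpha$ with columns
$\pm e_{p_1},\ldots,\pm e_{p_k}$, where $p_1,\ldots,p_k$ are distinct.
For a $k\times k$ matrix $g$, the matrix
\[
g_\alpha:=1+\alpha(g-1)\alpha^{\mathrm T}
\]
acts as $g$ on these $k$ vectors and fixes the other basis vectors.
We write $S^{[N]}$ for the set of all $g_\alpha$ with $g\in S$.

\begin{mainthm}
Let either $K_n=\SU(n)$ and $k\geq2$, or $K_n=\SO(n)$ and $k\geq3$.
There is $N_0=N_0(k)$ such that, for every dense subgroup $H\le K_k$ and every $N\geq N_0$,
the subgroup generated by $H^{[N]}$ has spectral gap in $K_N$.
\end{mainthm}

The number $N_0$ comes from a compactness argument and we give no bound for it.
We do not prove that $H$ itself has spectral gap, so the conjecture in full remains open.

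The groups in Main Theorem need not have property (T).
In \cite{ozawa}, Ozawa finds a substitute for property (T) in a similar situation,
and we take three ideas from that paper.
The first is to use $\Delta^2$ to bound the Laplacian of a \emph{second} family of generators,
made of commutators.
The second is to prove such a bound from the expansion of $\Delta^2$ due to
Kaluba--Kielak--Nowak (\cite{kkn}), in which the positive terms that come from
disjoint generators can be given as much weight as one likes.
The third is to apply the bound over and over, substituting the new generators for the old.
The estimates in \cite{ozawa} take place in Heisenberg subgroups, which a compact Lie group does not have.
Here their role is played by the fact that $g\otimes1$ commutes with $1\otimes h$.
The passage to a limiting cocycle follows Nitsche (\cite{nitsche}, see also \cite{fss}).
We also use Olshanskii's semigroup method (\cite{olshanskii}), Thom's almost laws (\cite{thom}),
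and the shrinking commutators of Solovay and Kitaev (see \cite{dn}).

We give three corollaries. Let $R_{ij}(\theta)$ denote the rotation by $\theta$ in the $(i,j)$-plane.
The first corollary concerns Kac's walk with a fixed angle.

\begin{corA}\label{cor:kac}
There is $N_0$ with the following property.
For every $\theta\notin\frac{\pi}{2}\IZ$ there is $c>0$ such that, for all $N\geq N_0$,
\[
\frac{1}{N(N-1)}\sum_{i\neq j}R_{ij}(\theta)\le1-\frac{c}{N}\quad\mbox{on }L^2_0(\SO(N)).
\]
\end{corA}

The standard representation shows that the order $1/N$ is sharp.
When $e^{\imath\theta}$ is transcendental, the earlier theorems do not apply
even to a subgroup of the group generated by the $R_{ij}(\theta)$.
Indeed, if an element of this group has algebraic trace,
then the trace does not depend on $\theta$, so it equals $N$ and the element is $1$.
Moreover, differentiation at $\theta=0$ maps the group onto $\IZ^{N(N-1)/2}$.

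\begin{corA}\label{cor:gates}
There is $n_0$ with the following property.
Let $S\subset\SU(2)$ be a finite symmetric set that generates a dense subgroup, and let $n\geq n_0$.
Then the gates from $S$ on each of $n$ qubits and the CNOT gates on each ordered pair of qubits
generate a subgroup with spectral gap in $\PU(2^n)$.
Hence every element of $\PU(2^n)$ is approximated within $\ve<1/2$
by a product of at most $C(S,n)\log(1/\ve)$ of these gates.
\end{corA}

A gate set with the latter property is called \emph{efficiently universal},
and the order $\log(1/\ve)$ is optimal by counting.
Harrow, Recht, and Chuang (\cite{hrc}) show that spectral gap implies efficient universality
and ask whether every universal gate set is efficiently universal.
For arbitrary $S$, the best earlier bound that we know is Kuperberg's
$(\log(1/\ve))^{1.44\ldots+o(1)}$ (\cite{kuperberg}).
His bound comes with a fast algorithm and ours does not.

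\begin{corA}\label{cor:expander}
If $N$ is large enough, then the Cayley graphs of $\SL_N(\IF_p)$ with respect to $\{a,b\}^{[N]}$
form an expander family, as $p$ runs over all primes and
$(a,b)$ runs over all generating pairs of $\SL_2(\IF_p)$.
\end{corA}

Outside a sparse set of primes, this follows from the theorem of Breuillard and Gamburd (\cite{brg})
on $\SL_2(\IF_p)$ itself. For pairs of elementary matrices it follows from \cite{ozawa}.

\section{Preliminary}\label{sec:prelim}

We write $[N]=\{1,\ldots,N\}$, $|\xi|^2=\xi^*\xi$, and $[g,h]=ghg^{-1}h^{-1}$.
Inequalities in a group algebra are understood in the full group $\cst$-algebra.
Matrices carry the operator norm. For a unitary representation and a $1$-cocycle $b$ into it,
one has the elementary estimates
\begin{align}
\|[g,h]-1\|&\le2\|g-1\|\,\|h-1\|,\label{eq:comm}\\
\|b([g,h])\|&\le\|g-1\|\,\|b(h)\|+\|h-1\|\,\|b(g)\|.\label{eq:commb}
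\end{align}

Fix $k\geq2$ and $r\geq1$. Let $F$ be the free group on $u_1,\ldots,u_r$ and let
$\cO$ be the coordinate ring of $\GL_k^r$ over $\IZ$.
We let $u_s$ stand also for the $s$-th generic matrix in $\GL_k(\cO)$.
Let $\rE_N$ be the set of placements and put
\[
G_N:=\langle g_\alpha: g\in F,\ \alpha\in\rE_N\rangle\le\GL_N(\cO).
\]
For every commutative ring $R$, a tuple $x\in\GL_k(R)^r$ gives a homomorphism $G_N\to\GL_N(R)$
by the specialization $u_s\mapsto x_s$.
The group $W_N$ of signed permutation matrices normalizes $G_N$.
It meets $G_N$ trivially, as one sees at $x=(1,\ldots,1)$.
We put $\Ga_N:=G_N\rtimes W_N\le\GL_N(\cO)$, and write $G_\infty,W_\infty,\Ga_\infty$ for the unions over $N$.
For $\bw=(w_1,\ldots,w_r)\in F^r$, put
\[
\Delta_\alpha(\bw):=\sum_{s=1}^r|1-(w_s)_\alpha|^2
\quad\mbox{and}\quad
\Delta_N(\bw):=\sum_{\alpha\in\rE_N}\Delta_\alpha(\bw).
\]
We omit $\bw$ when it is $(u_1,\ldots,u_r)$, and use the same notation for tuples $x$ of matrices.

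Elements of $\IN$ are called \emph{sites}, and the \emph{support} of a placement is $\{p_1,\ldots,p_k\}$.
An injection $[k]\to\IN$ is regarded as a placement with positive signs.
Note that $g_{-\alpha}=g_\alpha$. Three commutation relations will be used.
\begin{itemize}
\item[(R1)] Matrices with disjoint supports commute.
\item[(R2)] If a set of sites is identified with a product of two sets, then $g\otimes1$ commutes with $1\otimes h$.
In particular, for a \emph{grid}, by which we mean an injection $\gamma\colon[k]\times[k]\to\IN$,
and for $g,h\in F$, the elements
\[
\hat g:=\prod_j g_{\gamma(\cdot,j)}\quad\mbox{and}\quad\check h:=\prod_i h_{\gamma(i,\cdot)}
\]
commute.
\item[(R3)] Let $\alpha\colon[k]\to\IN$ be an injection with image $A$, and let $p\mapsto p'$ be a bijection
of $A$ onto a set $A'$ disjoint from $A$. Let $\varsigma_p$ be the sign change at $p$, and put
\[
\tilde g:=g_\alpha g_{\alpha'},\quad\sigma_p:=(p\ p'),\quad\sigma_p^+:=\varsigma_p\sigma_p\varsigma_p.
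\]
Then $\tilde g\sigma_p\tilde g^{-1}$ commutes with $\sigma_q^+$ for all $g\in F$ and $p,q\in A$.
\end{itemize}
For (R3), consider the span of the vectors $e_l+e_{l'}$ and the span of the vectors $e_l-e_{l'}$, $l\in A$.
Both matrices preserve both spans. The first matrix is the identity on the former
and the second is the identity on the latter.

A word $w\in F$ is an \emph{$\ve$-law} if $\|\rho(w)-1\|\le\ve$ for every homomorphism $\rho\colon F\to\U(k)$.
For $\cW\subset F$, put $\cW^{(0)}:=\cW$ and $\cW^{(j+1)}:=\{[v,w]:v,w\in\cW^{(j)}\}$.
The set $\cW^{(j)}$ is closed under inversion if $j\geq1$.

\section{Proof of Main Theorem, Prelude}\label{sec:prelude}

The following is our substitute for property (T).

\begin{thm}\label{thm:ineq}
There is $\ve_k>0$, depending only on $k$, with the following property.
Let $\cW\subset F$ be a set of $\ve_k$-laws of length at most $\ell$ and let $j\geq2$.
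Let $\bw\in F^r$ be a tuple whose entries are products of at most $m$ elements of $\cW^{(j)}$, where
\begin{equation}\label{eq:size}
8\sqrt r\,m\ell\le2^{2^{j-2}}.
\end{equation}
Then, for all large enough $N$, one has
\[\tag{$\heartsuit$}
\Delta_N(\bw)\le\tfrac12\Delta_N+\Delta_N^2\quad\mbox{in }\cst[G_N].
\]
\end{thm}

The term $\frac12\Delta_N$ cannot be dropped, because the finite dimensional unitary
representations of $G_N$ move in continuous families.
In this section we turn a failure of $(\heartsuit)$ into a cocycle with strong invariance properties.

\begin{lem}\label{lem:limit}
Let $\bw\in F^r$ and suppose that $(\heartsuit)$ fails for infinitely many $N$.
Then there are a unitary representation of $\Ga_\infty$ on a Hilbert space $\cH$
and a $1$-cocycle $b\colon G_\infty\to\cH$, with total range and with
$b(\sigma g\sigma^{-1})=\sigma b(g)$ for $\sigma\in W_\infty$, such that the following hold for all $g,h\in F$.
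\begin{enumerate}
\item $\sum_s\|b((u_s)_\alpha)\|^2=1$ and $\sum_s\|b((w_s)_\alpha)\|^2\geq1/2$ for every placement $\alpha$.
\item $h_\beta\,b(g_\alpha)=b(g_\alpha)$ whenever $\alpha$ and $\beta$ have disjoint supports.
\item $\check h\,b(\hat g)=b(\hat g)$ for every grid.
\end{enumerate}
\end{lem}
\begin{proof}
Constants in this proof do not depend on $N$.
For each $N$ in question, take a state on $\cst[G_N]$ that violates $(\heartsuit)$.
By averaging, we may assume that it is invariant under conjugation by $W_N$.
Since $\Delta_N(\bw)\le C\Delta_N$, the state is strictly positive at $\Delta_N$.
Let $\psi_N$ be its multiple with $\psi_N(\Delta_\alpha)=1$. Then
\[
\psi_N(\Delta_\alpha(\bw))\geq1/2\quad\mbox{and}\quad\psi_N(\Delta_N^2)\le C|\rE_N|.
\]
Since $\Delta_\alpha^2\le4r\Delta_\alpha$, one also has $|\psi_N(\Delta_\alpha\Delta_\beta)|\le4r$ for all $\alpha,\beta$.

As in \cite{kkn,ozawa}, we sort the terms $\Delta_\alpha\Delta_\beta$ of $\Delta_N^2$ by the overlap of the supports.
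For disjoint supports, $\psi_N(\Delta_\alpha\Delta_\beta)$ is a number $\Op_N\geq0$ that does not depend on $\alpha,\beta$.
If the supports share exactly one site, which is the $i$-th site of $\alpha$ and the $j$-th site of $\beta$,
then $(\alpha,\pm\beta)$ is in the $W_N$-orbit of $(\gamma(\cdot,j),\gamma(i,\cdot))$ for a grid $\gamma$. Put
\[
\Adj_N:=\sum_{i,j=1}^k\psi_N(\Delta_{\gamma(\cdot,j)}\Delta_{\gamma(i,\cdot)}).
\]
This number is real, as one sees by transposing the grid, and it is bounded.
For a given $\alpha$, only $O(N^{k-2})$ placements share two or more sites with it.
With the notation $(n)_l=n(n-1)\cdots(n-l+1)$, we get
\[
\frac{\psi_N(\Delta_N^2)}{|\rE_N|}=2^k(N-k)_k\Op_N+2^k(N-k)_{k-1}\Adj_N+O(N^{k-2}),
\]
and therefore
\[
(N-2k+1)\Op_N+\Adj_N\le O(1/N).
\]
It follows that $\Op_N\to0$ and $\limsup\Adj_N\le0$.

For each $g\in G_\infty$, the numbers $\psi_N(|1-g|^2)$ are bounded by the square of the word length of $g$
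in the generators $(u_s)_\alpha$, for large $N$.
So along a subsequence, the limit $\ip{\xi,\eta}:=\lim\psi_N(\eta^*\xi)$ exists for all $\xi,\eta$
in the complex augmentation ideal of $G_\infty$. Let $\cH$ be the associated Hilbert space.
The group $G_\infty$ acts on it by left multiplication and $W_\infty$ acts by conjugation. Put $b(g):=g-1$.
Then (1) is clear.

For commuting $g,h\in G_\infty$, one has
\begin{equation}\label{eq:square}
\|(1-h)b(g)\|^2=\ip{b(g)+b(g^{-1}),\,b(h)+b(h^{-1})}.
\end{equation}
Take $g=(u_s)_\alpha$ and $h=(u_t)_\beta$ with disjoint supports and sum over $s$ and $t$.
The result is $\lim\Op_N=0$. This proves (2) for the generators of $F$.
The general case follows from (R1) and the cocycle identity.

By (2), one has $b(\hat g)=\sum_jb(g_{\gamma(\cdot,j)})$ and $b(\check h)=\sum_ib(h_{\gamma(i,\cdot)})$.
Hence (R2) and \eqref{eq:square} give
\[
\sum_{s,t}\|(1-\check u_t)b(\hat u_s)\|^2
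=\sum_{i,j}\ip{\Delta_{\gamma(\cdot,j)},\Delta_{\gamma(i,\cdot)}}=\lim\Adj_N\le0.
\]
This proves (3) for the generators, and the general case follows from (R2).
\end{proof}

\section{Occupied sites and the one-site algebras}\label{sec:sites}

Throughout this section, $\cH$ and $b$ are as in Lemma~\ref{lem:limit}.
We will show that a commutator of two $\ve$-laws acts on $\cH$ by an operator
that is close to $1$ in norm.
Lemma~\ref{lem:one} treats the vectors that involve only one of the $k$ sites in question,
and Lemma~\ref{lem:many} treats the others.

For $A\subset\IN$, let $\Ga_A$ be the subgroup generated by the signed permutations
and the elements $g_\alpha$ that are supported in $A$.
For finite $A$, let $\cH_A$ be the space of $\Ga_{\IN\setminus A}$-fixed vectors and
$P_A$ the projection onto it.
By Lemma~\ref{lem:limit}(2), one has $b(g_\alpha)\in\cH_A$ if $\alpha$ is supported in $A$.
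Hence the union of the spaces $\cH_A$ is dense in $\cH$.
The next fact is standard (cf.\ \cite{olshanskii}).

\begin{lem}\label{lem:squares}
One has $P_AP_C=P_{A\cap C}$ for all finite sets $A$ and $C$.
\end{lem}
\begin{proof}
Let $\xi\in\cH_C$. Choose permutations $\sigma_n$ that fix $A$ pointwise and move $C\setminus A$ into $[n,\infty)$.
Then $P_A\sigma_n\xi=P_A\xi$. A weak limit point $\xi'$ of $\sigma_n\xi$ is fixed by every generator
supported outside $A\cap C$. So $P_A\xi=P_A\xi'=\xi'\in\cH_{A\cap C}$.
\end{proof}

Thus $\cH=\bigoplus_B\cH(B)$ over the finite sets $B$, with $\cH_A=\bigoplus_{B\subset A}\cH(B)$.
We say that the vectors of $\cH(B)$ \emph{occupy} the sites in $B$ and leave the other sites \emph{vacant}.
Signed permutations permute the spaces $\cH(B)$ in the obvious way.
For finite $A$, the group $\Ga_A$ fixes every vector that leaves $A$ vacant.
It commutes with $P_C$ for $C\supset A$, so it does not change the occupancy outside $A$.
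If $B$ and $B'$ are disjoint finite sets outside $A$, then Lemma~\ref{lem:squares} gives
\begin{equation}\label{eq:mult}
P_ATT'P_A=P_ATP_AT'P_A\quad\mbox{for }T\in\Ga_{A\cup B},\ T'\in\Ga_{A\cup B'}.
\end{equation}

Let $p\in\IN$, $h\in F$, and $i,j\in[k]$.
For a finite set $A\ni p$ and an injection $\beta\colon[k]\to\IN\setminus A$, put
\[
\Theta_p(h)_{ij}\,\xi:=P_A\,(p\ \beta(i))\,h_\beta\,(p\ \beta(j))\,\xi\quad\mbox{for }\xi\in\cH_A.
\]
This does not depend on $\beta$, and by Lemma~\ref{lem:squares} it does not depend on $A$.
So it defines a contraction on $\cH$, with adjoint $\Theta_p(h^{-1})_{ji}$.
The operator $\Theta_p(h)_{ij}$ preserves $\cH_A$ if $p\in A$ and is the identity on $\cH_A$ if $p\notin A$.
Hence it preserves each $\cH(B)$, and we may define $Z(h)_{ij}$ by
\[
Z(h)_{ij}:=\prod_{p\in B}\Theta_p(h)_{ij}\quad\mbox{on }\cH(B).
\]

\begin{lem}\label{lem:theta}
The operators $\Theta_p(h)_{ij}$ generate a commutative $\cst$-algebra.
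The operators $Z(h)_{ij}$ commute with $\Ga_\infty$, and for every $h$ and $i$ one has
\[\tag{$\spadesuit$}
\sum_{j=1}^kZ(h)_{ij}=1\quad\mbox{on }\cH\ominus\cH(\emptyset).
\]
\end{lem}
\begin{proof}
Operators at different sites commute by \eqref{eq:mult} and (R1).
For a single site $p\in A$, take a grid $\gamma$ outside $A$ and put $t_{ab}:=(p\ \gamma(a,b))$.
Let $g,h\in F$. Only one factor of $\check h$ acts nontrivially on $t_{jj'}\cH_A$,
and only one factor of $\hat g^{-1}$ acts nontrivially on $t_{ii'}\cH_A$. So
\[
P_At_{ii'}\,\hat g\check h\,t_{jj'}P_A
=(P_At_{ii'}\,g_{\gamma(\cdot,i')})(h_{\gamma(j,\cdot)}\,t_{jj'}P_A).
\]
The supports of $\gamma(\cdot,i')$ and $\gamma(j,\cdot)$ meet only in $\gamma(j,i')$.
By Lemma~\ref{lem:squares}, we may insert between the two brackets the projection $t_{ji'}P_At_{ji'}$,
which belongs to the set $(A\setminus\{p\})\cup\{\gamma(j,i')\}$.
The result is $\Theta_p(g)_{ij}\Theta_p(h)_{i'j'}P_A$.
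The same computation for $\check h\hat g$ gives the product in the opposite order.
By (R2), the two products are equal.

Next, take mutually disjoint copies $A_1,\ldots,A_k$ of $A$ outside $A$,
and let $\tau_j$ be an involution that exchanges $A$ with $A_j$ and fixes all other sites.
Identify $\bigcup_jA_j$ with $A\times[k]$ by means of the $\tau_j$.
Repeated use of \eqref{eq:mult} gives
\begin{equation}\label{eq:Z}
\ip{Z(h)_{ij}\xi,\eta}=\ip{(1\otimes h)\tau_j\xi,\tau_i\eta}\quad\mbox{for }\xi,\eta\in\cH_A.
\end{equation}
For $g\in\Ga_A$, one has $(g\otimes1)\tau_j\xi=\tau_jg\xi$.
So (R2) shows that $Z(h)_{ij}$ commutes with $g$ on $\cH_A$. As $A$ is arbitrary, it commutes with $\Ga_\infty$.

Finally, let $g\in F$ and let $\alpha$ be an injection with image $A$.
Let $\xi$ be the component of $b(g_\alpha)$ in $\cH\ominus\cH(\emptyset)$.
Since $\cH(\emptyset)$ consists of $\Ga_\infty$-invariant vectors,
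Lemma~\ref{lem:limit}(3) implies that $\sum_j\tau_j\xi$ is fixed by $1\otimes h$.
For $\eta\in\cH_A$ and $j\neq i$, the vectors $\tau_j\xi$ and $\tau_i\eta$ are orthogonal.
So \eqref{eq:Z} gives $\sum_jZ(h)_{ij}\xi=\xi$.
The $\Ga_\infty$-translates of such vectors $\xi$ are total in $\cH\ominus\cH(\emptyset)$, and $(\spadesuit)$ follows.
\end{proof}

For $g\in F$, let $\delta_t(g)$ be the norm of $g_\alpha-1$ on the space of vectors that occupy
at most $t$ sites in the support of $\alpha$. The occupancy elsewhere is arbitrary.
This number does not depend on $\alpha$, and one has
\[
\delta_t(g^{-1})=\delta_t(g),\quad\delta_t(gh)\le\delta_t(g)+\delta_t(h),\quad\delta_k(g)=\|g_\alpha-1\|.
\]

\begin{lem}\label{lem:one}
If $w$ is an $\ve$-law and $\ve\le1$, then $\delta_1(w)\le\sqrt{2k\ve}$.
\end{lem}
\begin{proof}
Let $p\in B$ and let $\beta\colon[k]\to\IN\setminus B$ be an injection.
The spaces $(p\ \beta(j))\cH(B)$, $j\in[k]$, are mutually orthogonal.
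The $k\times k$ operator matrix $\Theta_p(h)$ on $\cH(B)^k$ is the compression of $h_\beta$ to their direct sum.
In particular, it is a contraction.

Suppose first that $|B|\geq2$, and let $p\neq q$ be in $B$.
Evaluate the entries at a character of the commutative $\cst$-algebra that they generate on $\cH(B)$.
This gives contractive scalar matrices $\theta_l(h)$, $l\in B$. By $(\spadesuit)$,
\[
1=\sum_j\prod_{l\in B}\theta_l(h)_{ij}
\le\Bigl(\sum_j|\theta_p(h)_{ij}|^2\Bigr)^{1/2}\Bigl(\sum_j|\theta_q(h)_{ij}|^2\Bigr)^{1/2}\le1.
\]
So every row of the contraction $\theta_p(h)$ is a unit vector, and $\theta_p(h)$ is unitary.
Thus the compression $\Theta_p(h)$ is unitary for every $h\in F$.
The subspace to which we compress is therefore invariant, and $\theta_p\colon F\to\U(k)$ is a homomorphism.
It follows that $\|\theta_p(w)-1\|\le\ve$ and, by $(\spadesuit)$ again,
\[
\Bigl|1-\prod_{l\in B}\theta_l(w)_{ii}\Bigr|\le\sum_{j\neq i}|\theta_p(w)_{ij}|\,|\theta_q(w)_{ij}|\le\ve^2.
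\]
So both $\Theta_p(w)_{ii}$ and $Z(w)_{ii}$ are within $\ve$ of $1$ on $\cH(B)$.

Let $\cL$ be the spectral subspace of the normal operator $Z(w)_{ii}$ for the set $\{z:|z-1|>\ve\}$.
It is invariant under $\Ga_\infty$ and under all $\Theta_p(h)_{i'j'}$.
By the previous paragraph, it is the direct sum of the spaces $\cL_p:=\cL\cap\cH(\{p\})$.
Hence $\bigoplus_j\cL_{\beta(j)}=\cL\cap\cH_{\beta([k])}$ is invariant under every $h_\beta$.
So $\Theta_p$ is a unitary representation of $F$ on $\cL_p^k$ with commuting entries.
Evaluation at characters gives $\|\Theta_p(w)_{ii}-1\|\le\ve$ on $\cL_p$.
But $\Theta_p(w)_{ii}=Z(w)_{ii}$ on $\cH(\{p\})$, so $\cL=0$.

We have shown that $\|\Theta_p(w)_{ii}-1\|\le\ve$ on all of $\cH$.
Let $\alpha$ be an injection and let $\xi$ be a vector for which $p=\alpha(i)$
is the only occupied site in the support of $\alpha$.
Then $\ip{w_\alpha\xi,\xi}=\ip{\Theta_p(w)_{ii}\xi,\xi}$.
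To see this, let $\beta(l)=\alpha(l)$ for $l\neq i$ and take $\beta(i)$ far away.
Hence $\|w_\alpha\xi-\xi\|^2\le2\ve\|\xi\|^2$. Summing over the $k$ choices of $i$ finishes the proof.
\end{proof}

\begin{lem}\label{lem:many}
There is $C=C(k)$ such that, for all $g,h\in F$,
\[
\delta_2([g,h])\le C(\delta_1(g)+\delta_1(h))\quad\mbox{and}\quad
\delta_{t+1}(g)\le C\delta_t(g)\ \mbox{ for }t\geq2.
\]
\end{lem}
\begin{proof}
We use the notation of (R3), write $g$ for $g_\alpha$, and put $Y_p:=\tilde g\sigma_p\tilde g^{-1}$.
For $B\subset A$, let $\cV_B$ be the space of vectors that occupy exactly $B$ within $A\cup A'$.
There are only $2^k$ subsets $B$, and $A'$ can be chosen as far away as we like.
So it is enough to prove the estimates on unit vectors $\xi\in\cV_B$.
Note that $\tilde g=g$ on the vectors that leave $A'$ vacant.
Also, $\tilde g^{\pm1}$ is within $2\delta_t(g)$ of the identity on the vectors that
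occupy at most $t$ sites in $A$ and at most $t$ sites in $A'$.
In the first part below, $\approx$ means equality up to $O(\delta_t(g))$.

Let $|B|=t+1\geq3$ and let $p\neq q$ be in $B$.
Each of $\sigma_q^+\xi$, $\sigma_p\sigma_q^+\xi$, and $\sigma_p\xi$ occupies at most $t$ sites in $A$ and in $A'$.
So, by (R3),
\[
\sigma_q^+Y_p\xi=Y_p\sigma_q^+\xi\approx\sigma_p\sigma_q^+\xi=\sigma_q^+\sigma_p\xi.
\]
Thus $Y_p\xi\approx\sigma_p\xi$, and $\sigma_pg^{-1}\xi\approx\tilde g^{-1}\sigma_p\xi\approx\sigma_p\xi$.
Hence $g\xi\approx\xi$, which proves the second estimate.

From now on, $\approx$ means equality up to $O(\delta_1(g)+\delta_1(h))$.
The first estimate is clear for $|B|\le1$, so let $B=\{p,q\}$.
The vector $\sigma_p^+\xi$ occupies one site in $A$ and one in $A'$,
and $\sigma_p\sigma_p^+=\varsigma_p\varsigma_{p'}$. So
$Y_p\sigma_p^+\xi\approx\eta:=g\varsigma_p\xi$, and (R3) gives
\begin{equation}\label{eq:Y}
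Y_p\xi\approx\sigma_p^+\eta.
\end{equation}
For $l\in A\setminus B$, the element $\sigma_l^+$ fixes $\xi$, so it fixes $Y_p\xi$ by (R3).
Hence $\sigma_l^+\eta\approx\eta$.
The component of $\eta$ that leaves $l$ vacant is fixed by $\sigma_l^+$.
The component that occupies $l$ is moved to an orthogonal vector, so it is $\approx0$.
The component of $\eta$ that occupies at most one site of $A$ has norm at most $\delta_1(g)$,
because $\varsigma_p\xi$ is orthogonal to such vectors.
So $\eta$ is approximately in $\cV_B$.
As $\varsigma_p\cV_B=\cV_B$, this shows that $g$ approximately preserves $\cV_B$, and the same applies to $g^{-1}$.
Therefore $Y_p\xi=\tilde g\sigma_pg^{-1}\xi\approx\sigma_pg^{-1}\xi$. Comparison with \eqref{eq:Y} yields
\[
g^{-1}\xi\approx\varsigma_pg\varsigma_p\,\xi\quad\mbox{for unit vectors }\xi\in\cV_B.
\]
The same holds for $h$ and for $gh$. Since all of these approximately preserve $\cV_B$, we get
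\[
h^{-1}g^{-1}\xi\approx(\varsigma_pg\varsigma_p)(\varsigma_ph\varsigma_p)\xi\approx g^{-1}h^{-1}\xi.
\]
This says that $[g,h]\xi\approx\xi$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ineq}]
By Lemmas~\ref{lem:one} and \ref{lem:many}, there is $\ve_k>0$, depending only on $k$,
such that $\delta_k([v,w])\le1/4$ for all $\ve_k$-laws $v$ and $w$.
Suppose that $(\heartsuit)$ fails for infinitely many $N$ and take $b$ as in Lemma~\ref{lem:limit}.
By \eqref{eq:comm}, one has $2\delta_k(w)\le2^{-2^{i-1}}$ for $w\in\cW^{(i)}$ and $i\geq1$.
Let $M_i$ be the supremum of $\|b(w_\alpha)\|$ over $w\in\cW^{(i)}$.
Then $M_1\le4\ell$, and $M_{i+1}\le2^{-2^{i-1}}M_i$ by \eqref{eq:commb}.
Hence $M_j\le4\ell\,2^{-2^{j-2}}$. By \eqref{eq:size},
\[
\sum_s\|b((w_s)_\alpha)\|^2\le r(mM_j)^2\le1/4.
\]
This contradicts Lemma~\ref{lem:limit}(1).
\end{proof}

\section{Proof of Main Theorem, Postlude}\label{sec:postlude}

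We will apply $(\heartsuit)$ repeatedly, steering the generators toward the identity
so that they land at the scale of a given representation.
Let $\fk$ be the Lie algebra of $K_k$. For triples in a group, put
\[
x\times y:=([x_2,y_3],[x_3,y_1],[x_1,y_2])\quad\mbox{and}\quad\Phi(x):=x\times x.
\]
For triples in $\fk$, define $\times$ in the same way with the Lie bracket.
A nonzero triple $X\in\fk^3$ is \emph{standard} if $X\times X=X$.
Powers, exponentials, and logarithms of tuples are taken entrywise.
The next lemma is a variant of Thom's construction (\cite{thom}) that keeps track of the leading term.

\begin{lem}\label{lem:words}
There is a triple $\Psi$ of $\ve_k$-laws in three letters with the following property.
For each $j\geq0$ there are $c_j>0$, $D_j\geq2$, and a polynomial map $L_j\colon\fk^3\to\fk^3$ such that
\[
\log\Phi^j\Psi(e^{tY})=c_jt^{D_j}(L_j(Y)+O(t))\quad\mbox{as }t\to0,
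\]
uniformly for bounded $Y$. Moreover, $L_{j+1}=L_j\times L_j$, and $L_j(X)=X$ for standard $X$.
\end{lem}
\begin{proof}
By the pigeonhole principle, there is $n_1$ such that every $x\in\U(k)^3$ has a power $x^n$, $1\le n\le n_1$,
whose entries are within $1/4$ of $1$.
By \eqref{eq:comm}, the entries of $\Phi^i(x^n)$ are then within $2^{-2^i}$ of $1$. Put
\[
\Psi(x):=(\cdots(\Phi^i(x)\times\Phi^i(x^2))\times\cdots)\times\Phi^i(x^{n_1}).
\]
Since $\|[g,h]-1\|\le4\min\{\|g-1\|,\|h-1\|\}$, the entries of $\Psi(x)$ are within $4^{n_1}2^{-2^i}$ of $1$.
We fix $i\geq1$ so that this is at most $\ve_k$.

If $\log x=at^d(A+O(t))$ and $\log y=a't^{d'}(A'+O(t))$ with $d,d'\geq1$,
then the Baker--Campbell--Hausdorff formula gives $\log(x\times y)=aa't^{d+d'}(A\times A'+O(t))$.
Also $\log x^n=n\log x$. The remaining assertions follow by induction.
\end{proof}

The standard triples in the coordinate copies of $\mathfrak{su}(2)$, or of $\mathfrak{so}(3)$, span $\fk$.
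We concatenate them to get a spanning tuple $X=(X_1,\ldots,X_r)$ with $\|X_s\|\le1$. This fixes $r$.
There is $0<\eta_*\le1$ such that, whenever $Y\in\fk^r$ satisfies $\max_l\|Y_l-X_l\|\le\eta_*$, one can write
\begin{equation}\label{eq:span}
X_s=\sum_la_{sl}Y_l\quad\mbox{with }|a_{sl}|\le2.
\end{equation}
Given $\eta\le\eta_*$ and $t>0$, we call $x\in K_k^r$ a \emph{$t$-frame} if
$x=e^{tY}$ for some $Y\in\fk^r$ with $\max_s\|Y_s-X_s\|\le\eta$.

\begin{lem}\label{lem:steer}
There are $\eta,\tau,c>0$, $D\geq2$, and a finite set $\cS\subset F^r$ of tuples
that satisfy the hypothesis of Theorem~\ref{thm:ineq}, such that the following holds.
If $x$ is a $t$-frame and $t\le\tau$, then $\bw(x)$ is a $ct^D$-frame for some $\bw\in\cS$.
\end{lem}
\begin{proof}
Apply $\Psi$ to the letters $u_1,\ldots,u_r$ three at a time.
Let $\cW$ be the set of the resulting words and $\ell$ their maximal length.
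Apply $\Phi^j\Psi$ in the same way to get $\bz=(z_1,\ldots,z_r)$, with entries in $\cW^{(j)}$.
We also let $L_j$ act on $\fk^r$ three entries at a time, and use the maximum of the norms of the entries.

Let $C_0\geq1$ be a Lipschitz constant for $L_0$ on the unit ball around $X$.
If $\|A-X\|\le1$, then $\|A\times A-X\|\le6\|A-X\|$.
So for $\eta:=\eta_*/(6^jC_0)$, the bound $\|Y-X\|\le\eta$ implies $\|L_j(Y)-X\|\le\eta_*$.
Put $M:=\lceil2r/\eta\rceil$, and let $\cS$ consist of all tuples $\bw$ of the form
\[
w_s=z_1^{n_{s1}}\cdots z_r^{n_{sr}}\quad\mbox{with }|n_{sl}|\le2M.
\]
Here $m=2rM=O(6^j)$, so we can fix $j\geq2$ for which \eqref{eq:size} holds.

Let $x=e^{tY}$ be a $t$-frame. Apply \eqref{eq:span} to $L_j(Y)$ and
let $n_{sl}$ be an integer nearest to $Ma_{sl}$. Then
\[
\log w_s(x)=Mc_jt^{D_j}\Bigl(\sum_l\frac{n_{sl}}{M}L_j(Y)_l+O(t)\Bigr),
\]
and the sum is within $r/M\le\eta/2$ of $X_s$. The error term is uniform in $Y$ and in $\bw\in\cS$.
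So the lemma holds with $c=Mc_j$, $D=D_j$, and small $\tau$.
\end{proof}

\begin{proof}[Proof of Main Theorem]
Choose $N_0$ so that $(\heartsuit)$ holds for all $\bw\in\cS$ and $N\geq N_0$.
It does not depend on $H$. Fix $N\geq N_0$.
For an irreducible representation $\pi$ of $K_N$ and $x\in K_k^r$,
let $\lambda(x)$ be the least eigenvalue of $\pi(\Delta_N(x))$.
Specialize $(\heartsuit)$ at $x$ and evaluate it on a corresponding eigenvector. This gives
\begin{equation}\label{eq:step}
\lambda(\bw(x))\le\tfrac12\lambda(x)+\lambda(x)^2\quad\mbox{for }\bw\in\cS.
\end{equation}

Put $f(t):=ct^D$ and decrease $\tau$ so that $f(\tau)\le\tau/2$.
The images of $J:=[f(\tau),\tau]$ under the iterates of $f$ cover $(0,\tau]$.
Since $H$ is dense and $J$ is compact, there is a finite set $\mathcal F\subset H^r$
that contains a $t$-frame for every $t\in J$.

Let $(\xi_a)$ be an orthonormal basis of the Lie algebra of $K_N$ for the Hilbert--Schmidt norm $\|\cdot\|_2$.
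Define $\mu\geq0$ by the Casimir identity $\sum_a|d\pi(\xi_a)|^2=\mu^2$.
Then $\|d\pi(\xi)\|\le\mu\|\xi\|_2$ for every $\xi$.
For all but finitely many $\pi$, one has $t_*:=1/(2\sqrt k\,\mu)\le\tau$. Consider such a $\pi$.
Let $y=e^{t_*Y}$ be any $t_*$-frame, and put $Y_{s,\alpha}:=\alpha Y_s\alpha^{\mathrm T}$.
Then $\|t_*d\pi(Y_{s,\alpha})\|\le1$.
The placements of $\fk$ span the Lie algebra of $K_N$. So, by \eqref{eq:span},
each $\xi_a$ is a linear combination of the $Y_{s,\alpha}$ with coefficients bounded in terms of $k$ and $N$.
Since $|e^{\imath\phi}-1|\geq|\phi|/2$ for $|\phi|\le1$, we obtain
\[
\pi(\Delta_N(y))\geq\frac{t_*^2}{4}\sum_{s,\alpha}|d\pi(Y_{s,\alpha})|^2\geq\kappa,
\]
where $0<\kappa\le1/2$ depends only on $k$ and $N$.

Write $t_*=f^n(t)$ with $t\in J$, and take a $t$-frame $x\in\mathcal F$.
By Lemma~\ref{lem:steer}, a sequence of $n$ substitutions from $\cS$ takes $x$ to a $t_*$-frame $y$.
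By \eqref{eq:step}, the condition $\lambda<\kappa$ is preserved by each substitution.
As $\lambda(y)\geq\kappa$, it follows that $\lambda(x)\geq\kappa$. Thus
\[
\sum_{x\in\mathcal F}\pi(\Delta_N(x))\geq\kappa
\]
for all but finitely many $\pi$.
The set $H^{[N]}$ generates a dense subgroup of $K_N$.
So finitely many further elements of it take care of the remaining nontrivial representations.
\end{proof}

\section{Kac's walk and quantum gates}\label{sec:gates}

\begin{proof}[Proof of Corollary~\ref{cor:kac}]
The rotations by $\theta$ about the three coordinate axes generate a dense subgroup $H\le\SO(3)$.
Indeed, they have no common invariant line. Among the closed subgroups of $\SO(3)$ without an invariant line,
the proper ones are the three polyhedral groups.
In those, rotations of order at least $3$ about perpendicular axes have order $4$.

The placements of the generators of $H$ are the matrices $R_{ij}(\theta)$.
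Let $N_0$ be as in Main Theorem. For $A\subset[N]$, let $Q_A$ be the projection onto
the $\SO(A)$-invariant vectors in $L^2_0(\SO(N))$.
By Main Theorem, there is $c_0>0$, independent of $N$, such that every $A$ with $|A|=N_0$ satisfies
\[
\mathbb E_{i\neq j\in A}(1-R_{ij}(\theta))\geq c_0(1-Q_A)\geq c_0\,\mathbb E_{i\neq j\in A}(1-Q_{\{i,j\}}).
\]
We average this over $A$.
The operator $\mathbb E_{i\neq j}Q_{\{i,j\}}$ is Kac's walk with a uniformly random angle,
and its spectral gap on $L^2_0(\SO(N))$ is $\frac{N+2}{2N(N-1)}$ by Maslen's theorem (\cite{maslen}).
So we may take $c=c_0/2$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:gates}]
Let $\Lambda\le\U(2^n)$ be the group generated by the gates, where $n\geq3$.
Its image in $\PU(2^n)$ is dense by \cite{barenco}.
For $g\in\U(2)$ and a projection $\Pi$ on the qubits $2,\ldots,n$, put
$g^\Pi:=g\otimes\Pi+1\otimes(1-\Pi)$.
For commuting projections, one has the familiar identity
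\[
[g^\Pi,h^{\Pi'}]=[g,h]^{\Pi\Pi'}.
\]
Let $\Pi_c$ be the projection onto $|1\rangle$ on the qubit $c$ for $1<c<n$,
and let $\Pi_n$ be the projection onto $|-\rangle=(|0\rangle-|1\rangle)/\sqrt2$ on the qubit $n$.
Let $\mathsf X$ and $\mathsf Z$ be the Pauli matrices.
The CNOT gate from $c$ to $1$ is $\mathsf X^{\Pi_c}$, and the one from $1$ to $n$ is $\mathsf Z^{\Pi_n}$.
Conjugating them by $\langle S\rangle$ on the first qubit, we see that the closure of
$\{g:g^{\Pi_c}\in\Lambda\}$ contains $\SU(2)$ for each $c=2,\ldots,n$.
Iterated commutators then give a dense subgroup $H\le\SU(2)$ such that
$g^{\Pi_2\cdots\Pi_n}\in\Lambda$ for all $g\in H$.

Consider the $N:=2^{n-1}-1$ orthonormal vectors $|v\rangle|-\rangle$, $0\neq v\in\IF_2^{n-1}$.
The matrix $g^{\Pi_2\cdots\Pi_n}$ acts as $g$ on two of them and fixes the orthogonal complement of these two.
The CNOT gates among the first $n-1$ qubits permute the $N$ vectors as $\GL_{n-1}(\IF_2)$, which is $2$-transitive.
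Products of CNOT gates with target $n$ multiply $|v\rangle|-\rangle$ by $(-1)^{\chi(v)}$,
for any linear form $\chi$. So they realize all choices of signs on any two of the vectors.
Therefore $\Lambda$ contains $H^{[N]}$, inside the special unitary group $L\cong\SU(N)$ of the span of these vectors.

Let $N\geq N_0(2)$, and let $\xi$ be a unit vector in a unitary representation of $\PU(2^n)$
that each gate moves by at most $\delta$.
By Main Theorem, every element of $L$ moves $\xi$ by $O(\delta)$.
The same then holds for any fixed finite family of $\Lambda$-conjugates of $L$.
By density and simplicity, we can choose the family so that its Lie algebras span $\mathfrak{su}(2^n)$.
Then $\PU(2^n)$ is a product of boundedly many members of the family, so all its elements move $\xi$ by $O(\delta)$.
For small $\delta$, the average of the orbit of $\xi$ is a nonzero invariant vector. This proves the spectral gap.
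The last assertion follows from \cite{hrc}, applied to the gate set with the identity adjoined.
\end{proof}

\section{Expanders}\label{sec:expanders}

Over a finite field no steering is needed. It is enough to find substitutions that preserve generation.

\begin{proof}[Proof of Corollary~\ref{cor:expander}]
Let $k=2$, $r=3$, and $G=\SL_2(\IF_p)$ with $p\geq5$.
By Dickson's classification, a proper subgroup of $G$ is metabelian or has image $A_4$, $S_4$, or $A_5$
in $\mathrm{PSL}_2(\IF_p)$. So the nontrivial word
\[
\nu(a,b):=[[a^{60},b^{60}],[a^{60},b^{-60}]]
\]
is a law in every proper subgroup.
Let $\bz=(z_1,z_2,z_3):=\Phi^j\Psi\in F^3$, with $\Psi$ as in Lemma~\ref{lem:words}.
The word $[z_1,z_2]$ is nontrivial, because it is an entry of $\Phi^{j+1}\Psi$ and so has a nonzero leading term.
Hence $z_1$ and $z_2$ generate a free group of rank two,
and $v:=\nu(z_1,z_2)$ is a nontrivial word of length $d=O(4^j)$.
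Since $F$ embeds in $\SL_2(\IZ)$, the word $v$ is not a law in $G$ if $p\geq p_0(j)$.

Let $x$ be a generating triple of $G$, where $p\geq p_0(j)$.
We use the linear form of escape from subvarieties (cf.\ \cite{emo}).
Let $V$ be the space of functions on $G^3$ given by polynomials of degree at most $d$ in the $12$ matrix entries.
It is translation invariant, and its dimension is at most $d':=(d+1)^{12}$.
Generate $G^3$ by the elements $x_s^{\pm1}$ in each coordinate, and
let $V_n\subset V$ consist of the functions that vanish on the ball of radius $n$.
If $V_n=V_{n+1}$, then $V_n$ is translation invariant and hence zero. So $V_{d'}=0$.
The matrix entries of $v-1$ lie in $V$ and are not all zero.
Thus there is a triple $\mathbf y\in F^3$ of words of length at most $d'$ with $v(\mathbf y(x))\neq1$.
For $\bw:=\bz(\mathbf y)$, the first two entries of $\bw(x)$ violate the law $\nu$, so $\bw(x)$ generates $G$.

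The entries of $\Psi(\mathbf y)$ are $\ve_2$-laws of length $O(4^{12j})$.
So we can fix $j$ such that all the finitely many possible $\bw$ satisfy \eqref{eq:size} with $m=1$.
Let $N$ be so large that $(\heartsuit)$ holds for all of them.
Let $\pi$ be a nontrivial irreducible representation of $\SL_N(\IF_p)$, and define $\lambda(x)$ as before.
It is positive for every generating triple $x$, because $G^{[N]}$ generates $\SL_N(\IF_p)$.
Choose a generating triple $x$ that minimizes it, and choose $\bw$ for this $x$ as above. Then
\[
\lambda(x)\le\lambda(\bw(x))\le\tfrac12\lambda(x)+\lambda(x)^2,
\]
and so $\lambda(x)\geq1/2$. In particular $\lambda(a,b,1)\geq1/2$ for every generating pair $(a,b)$.
The primes below $\max\{5,p_0(j)\}$ contribute only finitely many graphs, all of which are connected.
\end{proof}

\end{document}
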